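\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\V}{\mathcal{V}}

\begin{document}

\title{Interpolation on surfaces of large degree in $\P^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a general surface of degree $d$ in $\P^3$. We prove that once $d$ and $e$ exceed an absolute constant, any number of general fat points, of any multiplicities, impose the expected number of conditions on sections of $\OO_S(e)$. For surfaces of large degree this establishes Huizenga's conjectural classification of special linear series, apart from a finite list of cases which does not depend on $d$.
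\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a surface $S\subset\P^3_\C$ of degree $d$, general points $p_1,\ldots,p_r\in S$, and positive integers $m_1,\ldots,m_r$. We write $\LL^S_e(m_1,\ldots,m_r)$ for the space of sections of $\OO_S(e)$ vanishing to order at least $m_i$ at each $p_i$, and $\LL^d_e(m_1,\ldots,m_r)$ when $S$ is general. Counting conditions gives
$$\dim\LL^S_e(m_1,\ldots,m_r)\geq\max\Big\{h^0(\OO_S(e))-\sum_{i=1}^r\binom{m_i+1}2,\,0\Big\}.$$
The series is \emph{nonspecial} if equality holds, and \emph{special} if not. The interpolation problem asks for a list of the special series.

For $S=\P^2$ the answer is predicted by the Segre-Harbourne-Gimigliano-Hirschowitz conjecture, and De Volder and Laface \cite{DL} made a similar prediction for $K3$ surfaces. Huizenga \cite{H} conjectured that on a very general surface of degree $d\geq4$ every special series is a multiple $\LL_e^S(2e)$ of a tangent plane section. These are special for all $e\geq2$ when $d=4$, for $2\leq e\leq5$ when $d=5$, and for $2\leq e\leq4$ when $d\geq6$. He showed that this is equivalent to the analog of Segre's conjecture, and proved it for multiplicities at most $4$.

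Other results restrict either the multiplicities or the line bundle. Alexander and Hirschowitz \cite{AH} proved nonspeciality when $e$ is large in terms of $S$ and $\max m_i$, and Zahariuc \cite{Z} treated arbitrary multiplicities in the primitive class of a very general $K3$ or abelian surface. The proof of Nagata's conjecture by OpenAI \cite{OAI} (see also Tevelev \cite{T}, Bruce \cite{B} and Ito \cite{I}) has led to sharp asymptotic statements. In particular Cao \cite{Cao}, completing work of Bruce and of Rollenske \cite{R}, showed that the $r$-point Seshadri constant of a very general surface of degree $d\geq4$ is $\sqrt{d/r}$. This determines the leading term of the dimension when the multiplicities are equal. Our main result determines the dimension exactly, with no hypothesis on the multiplicities or the number of points.

\begin{thmA}
There is an absolute constant $c_0$ such that if $d\geq c_0$ and $e\geq c_0$, then every series $\LL^d_e(m_1,\ldots,m_r)$ is nonspecial.
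\end{thmA}

Since a very general surface of degree at least $4$ has no line bundles other than the $\OO_S(e)$, this solves the whole interpolation problem on such a surface up to finitely many cases, provided its degree is large.

\begin{thmB}
There is a finite list of tuples $(e;m_1,\ldots,m_r)$ which contains every special series on every very general surface of degree $d\geq c_0$.
\end{thmB}

The examples above show that both $d$ and $e$ must be bounded below in Theorem A. The conjecture predicts that $c_0=6$ will do. Our constant is very large and we do not compute it. We leave open the degrees $d<c_0$, as well as the finitely many series in Theorem B.

We prove Theorem A by repeatedly degenerating $S$ to a union of two surfaces, as in \cite{H}. The difference is that we let fat points fall into the double curve, where they break into two monomial schemes in any proportion we like (Section \ref{degenSection}). This leads to long, thin schemes on surfaces of bounded degree. In Section \ref{asymSection} we compute the number of conditions they impose up to an error which is linear in $e$. In Section \ref{exactSection} we remove the error. There the problem becomes one about the splitting type of a vector bundle on $\P^1$, and a further degeneration supplies $k$ general modifications of this bundle, which suffice to correct an error exponentially large in $k$. In Section \ref{mainSection} we use collisions to reduce to the case where only boundedly many points have multiplicity of any given order of magnitude, and we finish the proof.

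Several of our tools come from earlier work. Lemma \ref{tate} is the shearing and compression argument of \cite{OAI}, in the tropical form used in \cite{B}. Lemma \ref{cut} is a version of the degenerations of Ciliberto and Miranda \cite{CM} and of Dumnicki's cutting method \cite{D}, and Lemma \ref{modify} is a vector bundle form of the reduction of Dumnicki and Jarnicki \cite{DJ}. Our use of staircases and collisions follows Evain \cite{E}. Rollenske and Cao also trade a fat point on $S$ for a thin scheme on a simpler surface, by means of finite covers.

\section{Staircases and limit linear series}\label{limitSection}

A \emph{staircase} is a nonincreasing sequence $\alpha=(\alpha_0,\alpha_1,\ldots)$ of nonnegative integers, its \emph{rows}, with finite sum $|\alpha|$, its \emph{length}. We identify it with the set $\{(i,j):0\leq i<\alpha_j\}$, and write $\rho(\alpha)$ for the largest number of equal nonzero rows. A subscheme of a smooth surface has \emph{shape} $\alpha$ if its ideal is $(x^{\alpha_j}y^j:j\geq0)$ in some analytic local coordinates. It is \emph{general} if the point and the coordinates are general. Transposing $\alpha$ does not change this notion. A collection of staircases is \emph{perfect for $(d,e)$} if, on a general surface $S$ of degree $d$, restriction from $H^0(\OO_S(e))$ to a general union of schemes of these shapes is an isomorphism.

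For real $a,b>0$, let $\Delta(a,b)$ be the triangle with vertices $(0,0)$, $(a,0)$, $(0,b)$, and define staircases
$$T(a,b)=\Big\{\frac ia+\frac jb<1\Big\},\qquad T^\circ(a,b)=\Big\{\frac{i+1}a+\frac{j+1}b\leq1\Big\}.$$
An $m$-uple point has shape $T(m,m)$. A \emph{$\delta$-point} has the shape obtained from $T(m,m)$ by adding $1$ to each of the first $u\leq m$ rows. There is one such shape of each length, and they are nested.

We often use the fact that an $n$-dimensional linear series on an irreducible curve has vanishing orders $0,\ldots,n-1$ at a general point. For example, a general curvilinear scheme imposes the expected number of conditions on any linear series on a surface.

Let $V$ be a finite dimensional space of holomorphic functions on a connected open subset of $\C^2$. The number of conditions imposed on $V$ by general schemes of given shapes is unchanged if we shrink the open set or change coordinates, and it can only drop in a limit. Rescaling $y$ degenerates $V$ to $\bigoplus y^jW_j$, where $W_j$ is the space of leading coefficients of the members divisible by $y^j$. We call this \emph{degenerating along $y=0$}. Rescaling $x$ about a point then gives the span of the initial monomials there. If the point is general, this is $\bigoplus y^j\C[x]_{<\dim W_j}$.

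Other limits are most easily taken over the algebraically closed field $\K$ of Hahn series in $\pi$ with real exponents, normalized by $\log|\pi|=-1$. The existence of a nonzero section vanishing on our schemes will always be a closed condition on an irreducible parameter space, so to exclude it in general it is enough to exclude it at one $\K$-point. Recall that for a meromorphic function $f$ on an annulus, $\log|f|$ is a piecewise linear function of the logarithm of the radius, whose slope increases at zeros and decreases at poles according to their orders. If the annulus reduces to a node of a curve, the slope entering it from a component is the pole order at the node of the normalized reduction of $f$ on that component. See \cite{BPR}.

\section{A degeneration method}\label{degenSection}

Let $S,S_1,S_2$ be general surfaces of degrees $d=d_1+d_2$, $d_1$, $d_2$, and put $C=S_1\cap S_2$. For $e\geq d_1$ we have
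$$h^0(\OO_S(e))=\ell_1+\ell_2,\qquad\ell_1=h^0(\OO_{S_1}(e)),\quad\ell_2=h^0(\OO_{S_2}(e-d_1)).$$
The next result divides a collection of staircases in exactly the same way.

\begin{proposition}\label{split}
Let $\alpha^1,\ldots,\alpha^r$ be nonempty staircases of total length $\ell_1+\ell_2$. Let $t_i\in[0,1]$ satisfy $\sum t_i|\alpha^i|=\ell_1$, and suppose $J=\{i:0<t_i<1\}$ is nonempty. There are staircases $\beta^i,\gamma^i\subset\alpha^i$, of total lengths $\ell_1$ and $\ell_2$, with the following properties.
\begin{enumerate}
\item We have $|\beta^i_j-t_i\alpha^i_j|<3/2$ and $|\gamma^i_j-(1-t_i)\alpha^i_j|<3/2$ for all $j$. These differences vanish if $i\notin J$.
\item Suppose $(\beta^i)$ is perfect for $(d_1,e)$, $(\gamma^i)$ is perfect for $(d_2,e-d_1)$, and
\begin{equation}\label{jets}
\sum_{i\in J}\rho(\beta^i)\leq h^0(\OO_C(d_2)),\qquad\sum_{i\in J}\rho(\gamma^i)\leq h^0(\OO_C(d_1)).
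\end{equation}
Then $(\alpha^i)$ is perfect for $(d,e)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the staircases.} Perturb the $t_i$ with $i\in J$ very slightly, so that together with $1$ they are linearly independent over $\Q$. As $c$ decreases through $(0,1)$, the sum $\sum_{i,j}\lceil t_i\alpha^i_j-c\rceil$ increases from at most $\ell_1$ to at least $\ell_1$. Each jump comes from one maximal run of equal rows in one staircase. Choose a jump value $c$, coming from rows $j_0\leq j<j_0+\rho$, at which the sum is $\ell_1-p$ with $0\leq p\leq\rho$. Put
$$\bar\beta^i_j=\lceil t_i\alpha^i_j-c\rceil,\qquad\bar\gamma^i_j=\lceil(1-t_i)\alpha^i_j+c\rceil-1.$$
These add up to $\alpha^i_j$ off the run and to $\alpha^i_j-1$ on it. We get the $\beta^i$ from the $\bar\beta^i$ by adding $1$ to the first $p$ rows of the run, and the $\gamma^i$ from the $\bar\gamma^i$ by adding $1$ to its first $\rho-p$ rows. Then (1) holds.

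\emph{Step 2: general position.} Let $G_1,G_2$ be equations of $S_1,S_2$, and let $G$ be a general form of degree $d$. For $i\in J$ choose a general point $p_i\in C$, with local coordinates $u=G_2/G$, $v=G_1$ and a general $w$ on $\P^3$. We place $\beta^i$ on $S_1$ using the coordinates $(u,w)$, and $\gamma^i$ on $S_2$ using $(v,w)$. The remaining staircases are placed generally on $S_1$ or $S_2$.

The ideal $(u^{\beta_j}w^j)$ is unchanged when $u$ is multiplied by a unit or altered by a multiple of $w^{\rho(\beta)}$. So it depends on $C$ only through the subscheme $\rho(\beta^i)p_i\subset C$. By \eqref{jets} these subschemes impose independent conditions on $H^0(\OO_C(d_2))$, which is the space of first order deformations of $C$ in $S_1$. Hence they are general as $S_2$ and the $p_i$ vary, and the schemes on $S_1$ are general. The same holds for $S_2$. We may therefore assume that both restriction maps are isomorphisms.

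\emph{Step 3: the limit.} Consider the surface $G_1G_2=\pi G$ over $\K$, which is $uv=\pi$ near $p_i$. For $i\in J$ we place $\alpha^i$ on it using the coordinates $(u-\pi^{1-t_i},w)$. For $i\notin J$ we lift the schemes already chosen. A section of $\OO(e)$ has the form $F=\pi^cF_1+G_1F_2$, where $F_1,F_2$ lie in fixed spaces of forms representing $H^0(\OO_{S_1}(e))$ and $H^0(\OO_{S_2}(e-d_1))$. Suppose $F\neq0$ vanishes on all the schemes. Scale it so that $F_1,F_2$ are integral and their reductions $\bar F_1,\bar F_2$ are not both zero. Since $0<c<1$, these vanish on the schemes with $i\notin J$ on their respective surfaces.

Fix $i\in J$ and drop it from the notation. Expand the coefficient of $w^j$ in $F$ in the monomials $u^a$ ($a\geq0$) and $v^b$ ($b\geq1$). At $u=\pi^{1-t}$ these terms have valuations at least
$$c+a(1-t)\qquad\text{and}\qquad bt,$$
which we call their weights. The coefficients of these powers of $\pi$ are the coefficient of $u^aw^j$ in $\bar F_1|_{S_1}$ and that of $v^{b-1}w^j$ in $\bar F_2|_{S_2}$. Vanishing to order $\alpha_j$ means that the values $z_n$ of the terms, indexed by their exponents in $u$, satisfy $\sum z_nP(n)=0$ for all polynomials $P$ of degree less than $\alpha_j$. So any $\alpha_j$ of the $z_n$ are combinations of the others with rational coefficients, and every $z_n$ has valuation at least the $(\alpha_j+1)$st smallest weight. The terms of strictly smaller weight are those with $a<\bar\beta_j$ or $b\leq\bar\gamma_j$. Thus $\bar F_1$ vanishes on every $\bar\beta^i$, and $\bar F_2$ on every $\bar\gamma^i$.

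\emph{Step 4: the run.} On the run, the terms $u^a$ and $v^b$ with $a=\bar\beta_j$ and $b=\bar\gamma_j+1$ have equal weight, and they are the two ends of the interval formed by the $\alpha_j+1$ lightest terms. The equations above force their leading coefficients to agree up to the sign $(-1)^{a+b}$. Write $w^{j_0}A(w)$ for the coefficient of $u^a$ in $\bar F_1|_{S_1}$, and $w^{j_0}B(w)$ for that of $v^{b-1}$ in $\bar F_2|_{S_2}$. Had we used the coordinates $u\exp(-Rw)$, $v\exp(Rw)$ at this point, the limit schemes would be the same and we would find
$$\exp((a+b)Rw)A(w)\equiv\pm B(w)\pmod{w^\rho}.$$
By Step 2, the space of $\bar F_1$ vanishing on all $\bar\beta^i$ maps isomorphically to $\C[w]/(w^p)$ by $\bar F_1\mapsto A$. Likewise the possible $\bar F_2$ map isomorphically to $\C[w]/(w^{\rho-p})$. Substitute $w/R$ for $w$ and let $R\to\infty$. The spaces of possible $A$ and $B$ tend to $\C[w]_{<p}$ and $\C[w]_{<\rho-p}$. For such polynomials $\exp((a+b)w)A\mp B$ solves a constant coefficient differential equation of order $\rho$, so it vanishes to order $\rho$ only if $A=B=0$. For large $R$ we conclude that $\bar F_1=\bar F_2=0$, a contradiction.
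\end{proof}

\section{Asymptotic bounds from ruled surfaces}\label{asymSection}

In this section a \emph{list} $\T$ is a finite list of pairs $(a_i,b_i)$ of positive reals, and its \emph{area} is $\frac12\sum a_ib_i$. Given a space of functions and numbers $N>0$, $\lambda>1$, a \emph{solution} is a nonzero member vanishing on schemes of shapes $T(\lambda Na_i,\lambda Nb_i)$.

We say $\T$ \emph{exhausts} a convex polygon $\Pi$ if, for all $\lambda>1$ and $c>0$ and all sufficiently large $N$, general schemes admit no solution among the Laurent polynomials with exponents within distance $c$ of $N\Pi$. This is invariant under translations and $\mathrm{GL}_2(\Z)$. We call $\T$ \emph{$\sigma$-full} if it exhausts the triangle $\Delta(\sigma h,h)$ having the same area as $\T$. Our goal is to produce two kinds of full lists.

A \emph{strip} $(g,I,w)$ consists of a genus $g$, a compact interval $I$, and a real affine function $w$. Its \emph{height} is $|I|$, its \emph{area} is $\int_Iw$, and its \emph{slope} is that of $w$. For a curve $C$ of genus $g$, a point $P\in C$ and $\eta\in\mathrm{Pic}^0C$, consider
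$$\bigoplus_j y^jH^0\big(C,\eta^j(\lfloor Nw(j/N)+c\rfloor P)\big),$$
where $j$ runs over the integers within distance $c$ of $NI$. This is a space of functions on a $\C^*$-bundle over $C\setminus P$. We define exhaustion of a strip as before, taking $(C,P,\eta)$ general, except that the schemes are taken in general \emph{product} coordinates $(x,y-y_0)$. Here $x$ is a coordinate on $C$, and $y$ is the fiber coordinate in a local trivialization. If $a\leq b$, a scheme of shape $T(a,b)$ in product coordinates depends only on its support. Twisting all the summands by one line bundle $A$ of degree zero does no harm, since $A$ embeds in $\OO_C(gP)$.

\begin{lemma}\label{cut}
In each of the following situations, if $\T_i$ exhausts the $i$th piece then the union of the $\T_i$ exhausts the whole.
\begin{enumerate}
\item A strip is cut into pieces $(g,I_i,w)$ by subdividing $I$, or a polygon is cut by horizontal lines. In the case of a strip, points from different lists may be required to lie on common fibers.
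\item The strip $(g_1+g_2,I,w_1+w_2)$ is cut into $(g_1,I,w_1)$ and $(g_2,I,w_2)$.
\item A triangle with barycentric coordinates $z_i$, $i\in\Z/3$, is cut into the three trapezoids $\{z_i\leq t_i,\ z_{i+1}\geq t_{i+1}\}$, where $(t_i)$ is an interior point.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case we choose data over $\K$ with general reductions, and show that a solution $F$ reduces to a solution for some piece.

(1) Put the points of $\T_i$ at $\log|y|=i$. The exponents of $y$ in the $i$th reduction of $F$ are at most those in the $(i+1)$st. For the first $i$ such that they do not exceed the upper end of $NI_i$, or the last $i$ if there is none, we get a solution for the $i$th piece.

(2) Let $C$ reduce to $C_1\cup C_2$, with one node $xx'=\pi$, let $P$ reduce to $C_1$, and let $\eta$ lift general line bundles of degree zero on $C_1,C_2$. Write $w_2(j)=\theta_0+\gamma j$ and $F=\sum f_jy^j$, and let $\ell_i(j)$ be the value of $\log|f_j|$ on $C_i$. Put $\T_1$ over $C_1$ at $\log|y|=0$, and $\T_2$ over $C_2$ at $\log|y|=\gamma$. Scale $F$ so that $\max\ell_1(j)=0$, and put $-\theta=\max(\ell_2(j)+\gamma j)$. By convexity on the annulus, the coefficients surviving in the second reduction have poles of order at most $\ell_1(j)-\ell_2(j)\leq\theta+\gamma j$ at the node. Those surviving in the first have poles of order at most $-\theta-\gamma j$. If $\theta\leq N\theta_0$ we have a solution for the second piece. Otherwise we have a solution on $C_1$ with poles of order at most $-Nw_2(j/N)$ at the node. This is impossible for general data, as it is impossible when the node is specialized to $P$.

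(3) Put $\T_i$ at points where the logarithm of the absolute value of the monomial with exponent $\nu$ is $\omega_i(\nu)$, where $\omega_i$ is the linear part of $z_{i+1}-z_i$. Let $\Lambda_i$ be the cone on which $\omega_i$ is the largest of the three forms. If $o$ is the given interior point, the $i$th trapezoid is cut out by $o+\Lambda_i$. Let $M_i$ be the logarithm of the largest term of $F$ at the $i$th location, and let $o'$ be the point where the three functions $\omega_i-M_i$ agree. The $i$th reduction has exponents in $o'+\Lambda_i$. For some $i$ we have $o'-No\in\Lambda_i$, and then $o'+\Lambda_i\subset No+\Lambda_i$.
\end{proof}

\begin{lemma}\label{tate}
\begin{enumerate}
\item Suppose $w\geq0$ on $I$ and $w$ vanishes at one end. Then $(1,I,w)$ is exhausted by any single pair $(a,b)$ of the same area with $b\leq|I|$.
\item If $\sigma\geq2$ and $s\geq4\sigma$, then every $s$-full list is $\sigma$-full.
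\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Pi$ be a triangle of area $ab/2$ whose projection to the first axis has length $a$, and let $F=\sum x^iG_i(y)\neq0$ have exponents in a translate of $N\Pi$. If $F$ is divisible by exactly $(y-1)^j$, then each nonzero $G_i$ has more than $j$ terms. The vertical chords of $N\Pi$ of length at least $j$ lie over an interval of length $a(N-j/b)$, so the leading coefficient of $F$ along $y=1$ vanishes at $x=1$ to at most this order. Thus the initial monomial of $F$ at $(1,1)$ has its exponent in $N\Delta(a,b)$.

(1) Take $C=\K^*/\pi^\Z$ and $P=1$, and let the sections of $\eta$ satisfy $f(x/\pi)=\pi^{-\theta}f(x)$. For a section of $\eta^j(nP)$, the function $\log|f|$ of $\log|x|$ has average slope $\theta j$ on each unit interval, and it is convex except that its slope may drop by at most $n$ at the integers. Its slopes at $t\in(0,1)$ therefore lie in $[\theta j-(1-t)n,\theta j+tn]$. So the reduction of a solution at $\log|x|=t$, $|y|=1$ has exponents within bounded distance of $N\Pi$, where
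$$\Pi=\{(i,j):j\in I,\ -(1-t)w(j)\leq i-\theta j\leq tw(j)\}.$$
This triangle has a horizontal base of length $ab/|I|\leq a$, so we can choose $\theta$ to make its projection have length $a$. By the first paragraph, the reduction does not vanish on $T(\lambda Na,\lambda Nb)$ at $(1,1)$ when $N$ is large.

(2) Give $x,y$ weights $1,\sigma$, and degenerate along a general cubic $f=y^2-x^3-c_1x-c_2$. If $f^jG$ has weighted degree at most $\sigma Nh+O(1)$, then $G$ has a pole of order at most $2\sigma(Nh-2j)+O(1)$ at infinity on the cubic. We arrive at the strip $(1,[0,h/2],2\sigma(h-2j))$ with $\eta$ trivial. In the construction above $\theta$ must now be an integer. But $w$ has slope $-4\sigma$, so by varying $t$ as well we still get every horizontal shear of $\Pi$, up to translation. Define $b$ by $sb^2=\sigma h^2$. Then $b\leq h/2$, so we can give $\Pi$ a projection of length $sb$. Passing to initial monomials at $(1,1)$ brings us to $\Delta(sb,b)$.
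\end{proof}

\begin{lemma}\label{trapezoid}
If $w\geq0$ on $I$, then $(3,I,w)$ is exhausted by any single pair $(a,b)$ of the same area with $a\leq b<|I|$.
\end{lemma}

\begin{proof}
Since $\lambda>1$, we may enlarge $w$ and $(a,b)$ slightly and assume $w>0$ on $I$. Write $w=w_1+w_2$, where $w_1,w_2$ vanish at opposite ends of $I$ and account for fractions $t$, $1-t$ of the area. By Lemmas \ref{tate}(1) and \ref{cut}(2), the list $(ta,b),((1-t)a,b)$ exhausts $(2,I,w)$. Take general data for it, with the two points lying over $R_1,R_2$. Glue $R_1$ to $R_2$, glue the fibers so as to identify the two points, and smooth the node to $xx'=\pi$, lifting the line bundle. This gives data of genus $3$ over $\K$.

Trivialize near the node so that the glued point is $y=1$, and place $\alpha=T(\lambda Na,\lambda Nb)$ at $x=\pi^{1-t}$, $y=1$, where $x$ is the coordinate at $R_1$. Scale a solution to have nonzero reduction. Its coefficient $f$ of $(y-1)^j$ has $\log|f|\leq0$ at both ends of the annulus, and has a zero of order $\alpha_j$ at distance $1-t$ from the first end. By convexity, its reduction vanishes to order at least $t\alpha_j$ at $R_1$ and at least $(1-t)\alpha_j$ at $R_2$. We get a solution in genus $2$, a contradiction.
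\end{proof}

Our first kind of full list consists of a few thin triangles and a rapidly decreasing sequence of small ones.

\begin{proposition}\label{thin}
Let $s$ be a positive integer and let $\T=\T'\cup\T''$ have area $sh^2/2$. Suppose $\T'$ has $r\geq1$ members, put $q=2r+7$, and suppose that for some $K\geq1$:
\begin{enumerate}
\item each $(a,b)\in\T'$ has $b\leq h/q$;
\item each $(a,b)\in\T''$ has $a\leq b\leq Ka$, and the products $a'b'\leq ab$ of members of $\T''$ have sum at most $Kab$;
\item $\sum_{\T''}ab<(h/2Kq)^2$.
\end{enumerate}
Then $\T$ is $s$-full.
\end{proposition}

\begin{proof}
Let $C$ be general of genus $g=r+3$, or $g=r$ if $\T''$ is empty, and let $D$ be a general effective divisor of degree $q\geq2g+1$. General $x,y\in H^0(\OO_C(D))$ map $C$ birationally to a plane curve $f=0$ of degree $q$, with $y^q$ appearing in $f$. Give $x,y$ weights $1,s$. If $f^jG$ has weighted degree at most $n=sNh+O(1)$, then $G|_C\in H^0(\OO_C((n-sqj)D))$. Degenerating along $f=0$ therefore reduces us to the strip $(g,[0,h/q],sq(h-qj))$, with $\eta=\OO_C(sq(qP-D))$ general. This strip has the same area as $\T$.

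By Lemma \ref{cut}(2) we may cut it into strips with proportional functions $w$ and the right areas: one of genus $1$ for each member of $\T'$, and one of genus $3$ for $\T''$. Lemma \ref{tate}(1) applies to the former. The last has slope less than $1/4K^2$ in absolute value, by (3). Cut it by Lemma \ref{cut}(1) into one piece of area $ab/2$ for each $(a,b)\in\T''$, in increasing order of area starting from the end where $w=0$. On the piece for $(a,b)$ we have $w<\sqrt{Kab/4K^2}\leq a/2$. Its height thus exceeds $b$, and Lemma \ref{trapezoid} applies.
\end{proof}

The second kind consists of fat points of nearly equal multiplicities.

\begin{proposition}\label{nearequal}
For every sufficiently large integer $s$ there are an integer $2\leq r\leq s^{10}$ and an $\epsilon>0$ such that every list $(m_1,m_1),\ldots,(m_r,m_r)$ with all ratios $m_i/m_{i'}\leq1+\epsilon$ is $s$-full.
\end{proposition}

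\begin{proof}
We abbreviate $(m,m)$ to $m$. In each step the list has the same area as the strip or polygon.

\emph{Step 1. A strip of genus $3$, height $h$ and integer slope $-p\leq0$ is exhausted by $m_1,\ldots,m_n$ if $n-3p$ is even and nonnegative, $h/2<m_i<h$, and $h(h-m_i)>\sum_l(h-m_l)^2$ for all $i$.}

We may take $\lambda$ close to $1$. Suppose there is a solution for general points, and hence for all points. After dividing by a power of $y$, we view it as a form $F$ of degree $H=Nh+O(1)$ on the fibers, with multiplicities at least $M_i=\lceil\lambda Nm_i\rceil$. Group the points into $p$ triples and some pairs, and specialize each group to its own general fiber, with local equation $x=0$.

For a pair, put both points on the fiber. Then $x^{M_1+M_2-H}$ divides $F$, and the quotient has multiplicities at least $H-M_2$ and $H-M_1$ at the two points.

For a triple, put the first point at $x=y=0$ and set $y=xu$. Then $F_1=x^{-M_1}F$ is holomorphic in $x$, and has multiplicity at least $H-M_1$ at $(x,u)=(0,\infty)$. Put the other two points at $(t,u_2)$ and $(\xi t,u_3)$, and write $F_1=\sum g_j(x)(u-u_2)^j(u-u_3)^{H-j}$. The elementary transform
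$$F_2=\sum g_j(x)(x-t)^{j-M_2}(x-\xi t)^{H-j-M_3}(u-u_2)^j(u-u_3)^{H-j}$$
is holomorphic. It has multiplicities at least $H-M_1$, $H-M_2$, $H-M_3$ at $(0,u_1)$, $(t,u_3)$, $(\xi t,u_2)$, where $u_1-u_2=\xi(u_1-u_3)$. Let $t\to0$ along a sequence for which the solutions converge to a nonzero limit. In the limit $F=x^{M_1+M_2+M_3-H}F_2(x,y/x)$, and $F_2$ has these multiplicities at three general points of the fiber.

Removing the vanishing just found raises the slope by one for each triple, and translates $\eta$, which remains general. We obtain a solution on a strip of height $h$ and slope $0$, with multiplicities $N(h-\lambda m_i)+O(1)$. The area of this strip is
$$\tfrac12\sum m_i^2-\sum h(\lambda m_i-h/2)=\tfrac12\sum(h-\lambda m_i)^2-\tfrac12(\lambda^2-1)\sum m_i^2.$$
Shrink the numbers $h-\lambda m_i$ by a common factor to numbers $\mu_i$ having this area, and cut the strip into pieces of areas $\mu_i^2/2$. The $i$th has height $h\mu_i^2/\sum\mu_l^2>\mu_i$. Lemmas \ref{cut}(1) and \ref{trapezoid} now give a contradiction.

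\emph{Step 2. Let $G$ be large. A strip of genus $3G$, height $1+\delta$ and slope $-\Sigma\leq0$ is exhausted by $n$ numbers sufficiently close to $1$ if $n\geq10(\Sigma+G)$ and $0<\delta\leq G/3n$.}

Cut it into $G$ strips of genus $3$ by Lemma \ref{cut}(2). Two or three of them share the fractional part of the slope equally and receive one point each, and Lemma \ref{trapezoid} applies to these. We choose between two and three so that the remaining points form $\lfloor\Sigma\rfloor$ triples and some pairs. Distribute these groups among the other strips, giving each between $2$ and $2n/G$ points, and give each strip the area of its points and slope equal to minus its number of triples. Step 1 applies since $2n\delta/G<1$.

\emph{Step 3. Put $q=6G+1$. A list exhausts a trapezoid with horizontal bases, height $H$ and widths $a-\sigma j$, $\sigma\geq0$, if it exhausts the strip of genus $3G$, interval $[0,H/q]$, slope $-q(2q+2+\sigma q)$ and the same area.}

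Rescaling $x$ about a general point, we may assume the left side of the trapezoid is $i=0$. On a general curve of genus $3G$ choose functions $x,y$ with simple poles at $q$ and $q+1$ general points. Their degrees are coprime, so they map the curve birationally to a curve $f=0$ of bidegree $(q+1,q)$, and $x^{q+1}y^q$ appears in $f$. If $f^jF$ has exponents near $N$ times the trapezoid, then
$$\deg_xF\leq Na-(q+1+\sigma q)j+O(1),\qquad\deg_yF\leq NH-qj+O(1).$$
Degenerate along $f=0$ and specialize the poles of $x$ to $P$. We get the stated strip, and the poles of $y$ make $\eta$ general.

\emph{Step 4.} Take $G=s^2$, $\delta=s^{-3/2}q^{-2}$ and $h=3s^2q(1+\delta)$, and cut $\Delta(sh,h)$ at its centroid as in Lemma \ref{cut}(3). In lattice coordinates making their bases horizontal, one trapezoid has height $h/3$ and $\sigma=s$, and the other two have height $sh/3$ and $\sigma=1/s$. All their widths lie between $h/3$ and $2sh/3$. Cut them into horizontal layers of height $q(1+\delta)$.

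We adjust this figure so that twice the area of each layer is an integer. The areas of the three trapezoids are proportional to $t_i(t_i+2t_{i+2})$, where $t_1,t_2,t_3$ are their heights divided by their present values. This map has invertible derivative at $(1,1,1)$. So the three areas can be rounded, by moving the center and changing $h$, with a relative change $O(1/sh^2)$ in the heights. Moving each dividing line by $O(1/h)$ then rounds the areas of the layers. Since $1/qh=o(\delta)$ as $s\to\infty$, each layer now has height $q(1+\delta')$ with $\delta/2\leq\delta'\leq2\delta$, and area $n/2$ with $s^2q^2\leq n\leq5s^3q^2$.

For large $s$, the strip associated to each layer by Step 3 satisfies the hypotheses of Step 2 with room to spare. The total number of points is $O(sh^2)=O(s^9)$. If the $m_i$ are close enough to $1$, a further small adjustment matches the areas exactly. Fullness is invariant under scaling the list, so we are done.
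\end{proof}

Fullness has the following consequences in a fixed degree.

\begin{lemma}\label{KV}
Let $\T$ be a $\sigma$-full list of area $\sigma h^2/2$, with $\sigma$ and all $a_i,b_i$ rational. Let $V$ be the space of polynomials with exponents in $\Delta(\sigma h',h')$. If $h'<h$, restriction of $V$ to general schemes of shapes $T(a_i,b_i)$ is injective. If $h'>h$, restriction to general schemes of shapes $T^\circ(a_i,b_i)$ is surjective.
\end{lemma}

\begin{proof}
Take the points and coordinates very general. The first claim follows by taking powers of a member of the kernel.

Let $X$ be obtained from the weighted projective plane of $\Delta(\sigma,1)$ by the weighted blowups with weights proportional to $(1/a_i,1/b_i)$. Let $H$ be the $\Q$-divisor at infinity with polygon $\Delta(\sigma,1)$, and let $E_i$ be the multiple of the $i$th exceptional curve which corresponds to vanishing on $T(a_i,b_i)$. Then $H^2=\sigma$ and $E_i^2=-a_ib_i$. So $L=hH-\sum E_i$ has square zero and is pseudoeffective, and by fullness it is not big. If its Zariski decomposition had a nonzero negative part, the positive part would have positive square. Hence $L$ is nef.

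For rational $h'>h$, the divisor $L'=h'H-\sum E_i$ is thus nef and big. The pair $(X,\lceil L'\rceil-L')$ is locally toric and klt, so Kawamata-Viehweg vanishing \cite[Theorem 2.70]{KM} gives $H^1(X,K_X+\lceil L'\rceil)=0$. At the $i$th point a form $F\,dx\wedge dy$ is a section of this sheaf exactly when $xyF$ has weighted order greater than $1$, that is, when $F$ vanishes on $T^\circ(a_i,b_i)$. The condition at infinity implies $F\in V$ for polynomials $F$. Surjectivity follows.
\end{proof}

\section{From asymptotic bounds to exact dimensions}\label{exactSection}

The goal of this section is to prove the following criterion.

\begin{theorem}\label{exact}
There is an absolute constant $\theta>0$ such that for every sufficiently large odd $k$ there is an $n_0(k)$ with the following property. Let $1\leq D<k$ and $n\geq n_0(k)$, and let $(\alpha^i)$ be staircases of total length $h^0(\OO_S(n))$, where $S$ has degree $D$. Suppose there are $20Dk^2$-full lists $\T^\pm$ of rational pairs, with areas within $2^{\theta k}n$ of $h^0(\OO_S(n))$, such that
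$$T(a_i^-,b_i^-)\subset\alpha^i\subset T^\circ(a_i^+,b_i^+),$$
where some indices may be omitted from $\T^-$. Then $(\alpha^i)$ is perfect for $(D,n)$.
\end{theorem}

We first record how a general modification changes a vector bundle on $\P^1$. The \emph{type} of $\bigoplus_{j=0}^{h-1}\OO(\kappa_j)$ is the sequence $\kappa_0\geq\cdots\geq\kappa_{h-1}$.

\begin{lemma}\label{modify}
Let $\E$ have type $\kappa$, and identify it with $\OO\otimes\C[Y]_{<h}$ near a point with local coordinate $\xi$. Let $\beta_0\geq\cdots\geq\beta_{h-1}\geq0$, and let $\E'\subset\E$ be spanned by the $\xi^{\beta_j}(Y+c)^j$ at this point and equal to $\E$ elsewhere. For general $c$, the type $\kappa'$ of $\E'$ is majorized by $\kappa-\beta$: we have $\sum\psi(\kappa'_j)\leq\sum\psi(\kappa_j-\beta_j)$ for every convex function $\psi$.
\end{lemma}

\begin{proof}
For general $c$, the fiber of $\E_{\leq j}=\bigoplus_{i\leq j}\OO(\kappa_i)$ maps isomorphically to $\C[Y]/(Y+c)^{j+1}$. Since $\beta$ is nonincreasing, $\E'\cap\E_{\leq j}$ then has colength $\beta_0+\cdots+\beta_j$ in $\E_{\leq j}$. So $\E'$ has a filtration with quotients $\OO(\kappa_j-\beta_j)$. This bounds $h^0$ of every twist of $\E'$, and these bounds are equivalent to the claim.
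\end{proof}

\begin{proof}[Proof of Theorem \ref{exact}]
Throughout, $n$ is large compared to any function of $k$. Put $h=\lfloor n/2k\rfloor+1$.

\emph{Step 1: a limit with $k$ parameters.} Let $C\subset S$ be a smooth section by a surface of degree $k$. Degenerating along $C$, and then at a general point of $C$, replaces $H^0(\OO_S(n))$ by $\bigoplus y^j\C[x]_{<\lambda_j}$, where $\lambda_j=h^0(\OO_C(n-kj))$. Consecutive nonzero $\lambda_j$ differ by at least $2k$.

Fix distinct $Q_1,\ldots,Q_{2k}\in\C$, and put $\xi_l=x-Q_l$ and $\Psi=\prod(\xi_l^2-4t_l)$, with $t_l>0$ small. Write $A_j=\lambda_{2j}$ and $B_j=\lambda_{2j+1}$ for $0\leq j<h$. Since $\Psi$ has degree $4k$, our space equals $\bigoplus(y^2-\Psi)^j(\C[x]_{<A_j}\oplus y\,\C[x]_{<B_j})$. Degenerating along $y^2=\Psi$ gives $\bigoplus y^jW_j$, where
$$W_j=\C[x]_{<A_j}\oplus\sqrt\Psi\,\C[x]_{<B_j}.$$
Let $\epsilon_1,\ldots,\epsilon_k$ be small positive numbers, to be chosen later, which together with $1$ are linearly independent over $\Q$. Put
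$$\gamma_l=\frac{1-\epsilon_l}{2Dk},\quad\gamma_{k+l}=1-\gamma_l\quad(1\leq l\leq k),\qquad t_l=t^{1/\gamma_l}\quad(1\leq l\leq2k).$$
The ratios of the $\gamma_l$ are irrational, so for each $j$ there is a $\tau\geq0$ with $\sum_l\lfloor\gamma_l\tau\rfloor=B_j$. Set $\nu_l(j)=\lfloor\gamma_l\tau\rfloor$. We claim that
\begin{equation}\label{limit}
\lim_{t\to0}W_j=H^0\Big(\P^1,(A_j-1)\infty+\sum_{l=1}^{2k}\nu_l(j)Q_l\Big).
\end{equation}

For $p\in\C[x]_{<B_j}$, the function $p\sqrt\Psi$ is holomorphic away from short cuts around the $Q_l$. It is the sum of a polynomial of degree less than $A_j$ and its principal parts at these cuts. Near $Q_l$ substitute $\xi_l=z+t_l/z$. Then $p\sqrt\Psi$ changes sign under $z\mapsto t_l/z$, so it equals $\sum_{i\geq1}g_{l,i}(p)(z^i-t_l^iz^{-i})$. Since $z^i+t_l^iz^{-i}$ is a polynomial in $\xi_l$, the principal part is
$$-2\sum_{i\geq1}g_{l,i}(p)\,t_l^iz^{-i}.$$
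Cauchy's estimate on a fixed circle bounds the $g_{l,i}$ exponentially in $i$, uniformly in $t$. As $t\to0$, the number $g_{l,i}(p)$ tends to the coefficient of $\xi_l^{i-1}$ in $p\prod_{l'\neq l}\xi_{l'}$. By Hermite interpolation, the functionals $g_{l,i}$ with $i\leq\nu_l(j)$ therefore have a bounded dual basis $p_{l,i}$. These indices are exactly those with $i/\gamma_l\leq\tau$, so the sum of the principal parts of $t_l^{-i}p_{l,i}\sqrt\Psi$ tends to $-2\xi_l^{-i}$. This proves \eqref{limit}.

\emph{Step 2: the shape of the limit.} The curve $C$ has degree $Dk$ and canonical bundle $\OO_C(D+k-4)$. Put $n_j=n-k(2j+1)$ and
$$\tau_j=Dn_j-\tfrac12D(D+k-4)+1=2Dk(h-1-j+\phi).$$
This is an integer because $k$ is odd, and $-1<\phi<1$ because $-k\leq n_{h-1}<k$. If $n_j\geq D+k-3$, then $B_j=k(\tau_j-1)$ by Riemann-Roch. We may then take $\tau=\tau_j$, since $\lfloor\gamma_l\tau_j\rfloor+\lfloor(1-\gamma_l)\tau_j\rfloor=\tau_j-1$. For the remaining $j$ we have $B_j\leq Dk(D+k-2)/2$, and both $\tau_j$ and $\tau\leq B_j/k+2$ are less than $2Dk$. In all cases we find for $l\leq k$ that $\nu_l(j)=h-1-j-\beta_l(j)$, where
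$$\beta_l(h-1)=0,\qquad\beta_l(j)=\lceil\epsilon_l(h-1-j+\phi)-\phi\rceil\quad(j<h-1).$$
The sequence $\beta_l$ is nonincreasing, and it differs from $\epsilon_l(h-1-j)$ by at most $2$.

Put $\iota=1$ if $\phi\leq0$, and $\iota=0$ otherwise. For each integer $0\leq u\leq h/3$ there is an open interval of values $\epsilon_l=O(1/h)$ for which $\beta_l(j)=\iota+1$ when $j<u$, and $\beta_l(j)=\iota$ when $u\leq j<h-1$. We call such an index $l$ a \emph{$u$-step}.

\emph{Step 3: the bundles.} Our limit space is the space of sections of a split bundle of rank $h$ on $\P^1$. For $l\leq k$, its stalk at $Q_l$ is spanned by the $\xi_l^{1-h+\beta_l(j)}Y^j$, where $Y=\xi_ly$. Let $\V_0$ be the larger bundle obtained by deleting the $\beta_l$ from these exponents. Let $\V_l\subset\V_{l-1}$ be the modification at $Q_l$ described in Lemma \ref{modify}, with the sequence $\beta_l$ and a general constant $c_l$.

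All the pole orders involved are nonincreasing in $j$, so each stalk is preserved by adding a regular function to $y$. The substitution $y\mapsto y+\sum_{i\leq l}c_i/\xi_i$ therefore identifies $\V_l$ with the bundle for which all the $c_i$ are zero. In particular $\V_l$ has type
$$v_l(j)=A_j+B_j-1+\sum_{i>l}\beta_i(j)\geq0,$$
and $H^0(\V_k)$ is our limit space up to a change of coordinates.

Let $Z$ be a general union of schemes of shapes $\alpha^i$ in the $(x,y)$-plane, and let $\E_l$ be the kernel of $\V_l\to x_*\OO_Z$. Step 4 will show that this map is surjective. Then $\chi(\E_k)=0$, the mean of the type of $\E_l$ is
$$\mu_l=-1+\frac1h\sum_{i>l}\sum_j\beta_i(j),$$
and Lemma \ref{modify} applies to $\E_l\subset\E_{l-1}$. We must show that $h^0(\E_k)=0$.

Call $\E_l$ \emph{$M$-narrow} if there is an interval of length $M$, at distance at most $1$ from $\mu_l$, such that no entry of its type lies above the interval, and the entries below it are the same as for $\V_l$. We call these entries \emph{low}. Our choices will make $M$ and all the $h\epsilon_l$ bounded in terms of $k$. Thus all the entries are bounded in terms of $k$, and so is the number of low entries.

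\emph{Step 4: the initial bound.} Put $M_0=10^7$, and let $M_1=2^pM_0$ be the least such number exceeding $k^42^{\theta k}$. We begin with $p$ \emph{rounds}, for $M=M_1,M_1/2,\ldots,2M_0$. Each consists of $C_1$ indices with $h\epsilon_l$ very close to $M/10^4$, where $C_1\geq10^5$ is an absolute constant determined in Step 5. With $\theta=1/8C_1$, the rounds use at most $k/4$ indices. All later indices will be $u$-steps. The first round alone gives $\mu_0\geq4M_1$.

Let $\sigma$ be a rational number within $1/h$ of $4Dk^2+\sum\epsilon_l$, so that $v_0(j)=\sigma(h-j)+O(k^3)$. By Lemma \ref{tate}(2) the lists $\T^\pm$ are $\sigma$-full. Write their areas as $\sigma h_\pm^2/2$. From $\sum(v_0(j)+1)=\deg Z+h(\mu_0+1)$ we get
$$\sigma(h-h_\pm)=\mu_0+O(k^32^{\theta k}),$$
and in particular $h_+<h-3$. The space $H^0(\V_0(-a))$ degenerates to the span of the $x^iy^j$ with $0\leq i\leq v_0(j)-a$. By Lemma \ref{KV}, its restriction to $Z$ is injective for $a\geq\mu_0+M_1/3$ and surjective for $a\leq\mu_0-M_1/3$. In the first range $h^0(\E_0(-a))=0$, and in the second $h^1(\E_0(-a))=h^1(\V_0(-a))$. So $\E_0$ is $M_1$-narrow.

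\emph{Step 5: each round halves $M$.} Let $\kappa$ be the type of $\E_{l-1}$ and write $\beta=\beta_l$. Suppose each $\kappa_j-\beta(j)$ either lies in an interval $I$, or lies below $I$ and equals $v_l(j)$. By Lemma \ref{modify}, $\E_l$ has no entries above $I$, and $h^1(\E_l(-a-1))\leq h^1(\V_l(-a-1))$ for $a\leq\lceil\min I\rceil$. The reverse inequality always holds. So $\E_l$ and $\V_l$ have the same entries below $I$.

Now suppose $\E_{l-1}$ is $M$-narrow. Its low entries satisfy $\kappa_j-\beta(j)=v_l(j)$. Since $\kappa$ and $\beta$ are both nonincreasing, the other numbers $\kappa_j-\beta(j)$ lie in an interval of length $M$, provided $\beta(0)\leq M$. So $\E_l$ is again $M$-narrow.

Consider the round for $M$, and put $w=M/10^4$. Let $x_j=\kappa_j-\mu_{l-1}$, and let $z_j$ be $\beta(j)$ minus its mean, so that $z_j$ is within $5$ of $w(h-1-2j)/2h$. We use angle brackets for averages over $j$. Since
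$$\sum_jx_j\frac{h-1-2j}2=\frac14\sum_{i,j}|x_i-x_j|\geq\frac h4\sum_j|x_j|,$$
we have $\langle xz\rangle\geq w\langle|x|\rangle/5$. Narrowness gives $\langle x^2\rangle\leq2M\langle|x|\rangle+1$. By Lemma \ref{modify}, the variance of the next type is at most
$$\langle(x-z)^2\rangle\leq\langle x^2\rangle-\frac w{5M}\big(\langle x^2\rangle-1\big)+w^2.$$
The right side is a contraction in $\langle x^2\rangle$ with fixed point $1+M^2/2000$. After an absolutely bounded number of indices the variance is thus at most $M^2/1000$, and it stays so.

From then on fewer than $h/10$ entries have $|x_j|\geq M/8$. Such an entry is among the first or last $h/10$, so $z_j$ has the sign of $x_j$ and $w/5\leq|z_j|\leq w$. By the first paragraph of this step, an interval $[\mu_{l-1}-R,\mu_{l-1}+R]$ as in the definition of narrowness can be replaced at the next index by one of radius $\max\{R-w/5,M/8+w\}$ about $\mu_l$. After $5\cdot10^4$ more indices the radius is at most $M/4$. This determines $C_1$, and shows that $\E_l$ is $M_0$-narrow at the end of the rounds and at all later indices.

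Steps 4 and 5 apply without change to the subbundles $\V_l'$ and $\E_l'$ of rank $h-1$ consisting of the polynomials of degree less than $h-1$ in $y$. We have $\E_l/\E_l'=\OO(v)$, where $v=v_l(h-1)$ does not depend on $l$.

\emph{Step 6: the last indices.} Put $u=\lfloor h/3\rfloor$ and $p_1=3M_0+3$. We end the sequence with $p_1$ $u$-steps, then $p_2$ $1$-steps, and then one $0$-step. The unused indices before these are $0$-steps. The number $p_2$ is chosen as follows:
\begin{itemize}
\item[(a)] if $\iota=0$, then $p_2=0$;
\item[(b)] if $\iota=1$ and $v\leq k/4$, then $p_2=v+1$;
\item[(c)] if $\iota=1$ and $v>k/4$, then $p_2=3\cdot2^{p_1}$.
\end{itemize}
Normalize the type $\kappa$ of $\E_l$ or $\E_l'$ by setting $x_j=\kappa_j+1-\iota(k-l)$. Up to majorization, a $u'$-step subtracts $1$ from the $u'$ largest $x_j$, and in the case of $\E_l$ it also adds $\iota$ to the smallest. During the $u$-steps we follow $\E_l'$ in case (b), and $\E_l$ otherwise. When $m$ of the $u$-steps remain, $\sum x_j$ equals $mu$ in cases (a) and (b), and $m(u-1)-1$ in case (c).

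At the start of the $u$-steps there are no low entries. Indeed, the mean of the type is at most $2(p_1+p_2+1)$, whereas $v\geq2k$ in case (a), $v_l(h-2)\geq4k$ in case (b), and $v>k/4$ in case (c). So the $x_j$ lie within $M_0$ of their mean $p_1/3+o(1)$, and hence in $[0,p_1]$.

In cases (a) and (b), if the $x_j$ lie in $[0,m]$ and have sum $mu$, then at most $u$ of them equal $m$ and at least $u$ are positive. So after the next step they lie in $[0,m-1]$, and at the end of the $u$-steps they all vanish. In case (a) this says $h^0(\E_k)=0$. In case (b) it says that $\E_l(l-k)$ is an extension of $\OO(-2)$ by $\OO(-1)^{h-1}$, so the normalized type of $\E_l$ has no positive entries.

In case (c), let $\Phi$ be the sum of the distances from the $x_j$ to $[0,m]$. At most $u+\Phi$ entries are at least $m$, and at least $u-2-\Phi$ are positive. More precisely, the first bound involves only the entries below $0$, and the second only those above $m$. A $u$-step therefore replaces $\Phi$ by at most $2\Phi+3$. At the end of the $u$-steps we have $\Phi\leq p_2$.

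Thus in cases (b) and (c), when the $1$-steps begin, the positive entries of the normalized type of $\E_l$ have sum at most $p_2$. Before each remaining step we have $\sum x_j=-1$, so the smallest entry is negative. Each $1$-step then lowers the sum of the positive entries unless it is already zero, and no step increases it. At $l=k$ this sum is $h^0(\E_k)$, which is therefore zero.
\end{proof}

\section{Arbitrary fat points on a general surface of large degree}\label{mainSection}

Before proving the main theorem, we use the case $D=1$ of Theorem \ref{exact} to reduce the number of points.

\begin{proposition}\label{collide}
There is an absolute constant $K$ such that every general union of fat points on a smooth surface specializes to a general union of $\delta$-points, of which at most $K$ have length in any one interval $[2^i,2^{i+1})$.
\end{proposition}

\begin{proof}
Suppose $Z\subset\C^2$ has length $\ell$ with $\binom{n+2}2\leq\ell<\binom{n+3}2$, and imposes the expected number of conditions in degrees $n$ and $n+1$. Its limit under homotheties has a homogeneous ideal between $(x,y)^{n+2}$ and $(x,y)^{n+1}$, determined by a linear series on $\P^1$. Rescaling about a general point of this $\P^1$ gives a $\delta$-point. We can perform this collision in any chart of the surface.

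Fix a large odd $k$, and let $r,\epsilon$ be given by Proposition \ref{nearequal} for $s=20k^2$. Consider $r$ general $\delta$-points whose lengths are at least $\ell_0$ and have ratios at most $1+\epsilon$. Define $n$ as above. Changing the length of one of them by at most $n+2$, we can make the total length $\binom{n+2}2$ or $\binom{n+3}2$. Each shape lies between some $T(m,m)$ and $T^\circ(m+2,m+2)$. For large $\ell_0$ the resulting lists are $s$-full, and their areas are within $O(rn)$ of the total length. As $r\leq s^{10}$ is polynomial in $k$, Theorem \ref{exact} applies. So these $r$ points collide to one $\delta$-point.

The theorem of Alexander and Hirschowitz \cite{AH} says that general fat points of multiplicity at most $m$ in $\P^2$ impose the expected number of conditions in every degree exceeding a bound which depends only on $m$. So the fat points of length less than $\ell_0$ are either bounded in number or can all be collided to one $\delta$-point. After this, collide groups of $r$ points as above for as long as possible. In the end each interval $[\ell,(1+\epsilon)\ell]$ with $\ell\geq\ell_0$ contains fewer than $r$ lengths.
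\end{proof}

To keep track of shapes under Proposition \ref{split}, we say that $(a,b,\zeta)$ is a \emph{frame} for $\alpha$, of \emph{weight} $ab$, if
$$T((1-\zeta)a,(1-\zeta)b)\subset\alpha\subset T((1+\zeta)a,(1+\zeta)b),$$
where the first set is empty if $\zeta\geq1$. Comparing the ends of two equal rows gives
\begin{equation}\label{rho}
\rho(\alpha)\leq2\zeta b+b/a+1.
\end{equation}
By part (1) of Proposition \ref{split}, the piece of $\alpha$ corresponding to the fraction $t$ has the frame
\begin{equation}\label{frame}
(ta,\ b,\ \zeta+2/ta).
\end{equation}
We call this \emph{splitting the side $a$}. By transposing first, we can split the side $b$ instead.

Let $K_1=\max\{K+1,1010\}$. A collection of framed staircases is \emph{round} if every frame has $ab\geq1$, $1/10\leq a/b\leq10$ and $\zeta\sqrt{ab}\leq140$, and at most $K_1$ weights lie in any interval $[2^i,2^{i+1})$. If its total length is $L$, then its largest weight is at least a constant times $L$, and the differences between the lengths and half the weights have absolute values summing to $O(\sqrt L)$.

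\begin{proof}[Proof of Theorem A]
Choose a large odd $k$, then $n_1$ large in terms of $k$, and then $c_0$ large in terms of $n_1$. Implied constants are absolute. By adding simple points, we may assume the fat points have total length at least $h^0(\OO_S(e))$. Apply Proposition \ref{collide}, and then discard some $\delta$-points and shorten one, until equality holds. It is enough to show that the resulting collection is perfect for $(d,e)$. It is round, if we give the $\delta$-point of length $\ell$ the frame $(\sqrt{2\ell},\sqrt{2\ell},2/\sqrt{2\ell})$.

\emph{Step 1: reduction to $e-d\geq n_1$.} Suppose $d>e-n_1$, and apply Proposition \ref{split} with $d_1=e-n_1$. Then $\ell_2\leq\binom{n_1+3}3$. Take $t_i=1$ except for the longest $\delta$-point $\alpha$, for which $1-t=\ell_2/|\alpha|$. Since $c_0$ is large, $(1-t)\alpha_0<1/2$. So $\gamma$ has rows at most $1$; it is curvilinear, and hence perfect for $(d_2,n_1)$. The staircase $\beta$ is obtained by removing at most $1$ from each row of $\alpha$, so $\rho(\beta)\leq2$ and \eqref{jets} holds. We are left with a round collection for $(e-n_1,e)$.

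From now on we always take $d_1=\lfloor d/2\rfloor$. Both resulting pairs $(d_1,e)$ and $(d_2,e-d_1)$ again satisfy the inequality $e-d\geq n_1$, and both bounds in \eqref{jets} are at least $d^3/100$.

\emph{Step 2: reduction to $k^7\leq d<2k^7$.} Suppose $d\geq2k^7$. We show that a round collection can be split into two round collections. We have $h^0(\OO_S(e))=\sum_{i<d}\binom{e-i+2}2$. The terms decrease, and their ratios to $(d-i)^2$ increase, so the fraction $f=\ell_1/(\ell_1+\ell_2)$ lies in $[1/3,7/8]$.

Order the staircases by decreasing weight. Let $p$ be the first index such that the next weight, if there is one, is at most $1/100$ of the sum of the first $p$. Then $p\leq100$, and each of the first $p$ weights is at least $1/100$ of the largest. Give the $i$th of the remaining staircases the value $t=\lfloor if\rfloor-\lfloor(i-1)f\rfloor\in\{0,1\}$. By partial summation, the weight they send to $S_1$ differs from $f$ times their total weight by at most the largest of their weights. So the equation $\sum t_i|\alpha^i|=\ell_1$ is solved by giving the first $p$ staircases a common value $t$ with $|t-f|\leq1/50$. In particular $1/10\leq t\leq9/10$.

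Split the longer side of each of these $p$ staircases. The ratios of sides remain in $[1/10,10]$, and by \eqref{frame} the new value of $\zeta\sqrt{ab}$ is at most $0.95\cdot140+7=140$. On each surface, an interval $[2^i,2^{i+1})$ now contains at most $\frac78K_1+1+100\leq K_1$ weights. Both collections are thus round, and \eqref{jets} holds by \eqref{rho}.

\emph{Step 3: making the large staircases thin.} Now $k^7\leq d<2k^7$, and $e$ is large in terms of $k$. Call a staircase \emph{large} if its weight is at least $e^2/k^4$, and \emph{small} otherwise. There are $O(\log k)$ large staircases, with sides $O(k^{7/2}e)$, and the small ones have total weight $O(e^2/k^4)$. Transpose the large ones so that $a\geq b$.

We continue to halve the degree until it is less than $k$. At each stage we send all the small staircases to $S_1$, and split all the large ones with a common $t$. We split the side $b$ while the degree is at least $2k^2$, and the side $a$ afterwards. A surface of degree $d'$ arising in this process carries about $d'e^2/2$ sections, so it receives about the fraction $d'/d$ of the weight of each large staircase. The first phase therefore divides $b$ by a factor of order $k^5$, and the second divides $a$ by a factor of order $k$. In particular $a\geq b$ throughout. By \eqref{frame}, each stage increases $\zeta b$ by at most $2$, so $\zeta b=O(\log k)$.

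By \eqref{rho}, the sums in \eqref{jets} are $O(k^5\log^2k)$ in the first phase, where the bounds are at least $k^6/100$. They are $O(\log^2k)$ in the second phase, where the bounds are at least $k^3/100$. So Proposition \ref{split} applies at every stage.

\emph{Step 4: conclusion.} We are left with pairs $(D,n)$, where $D<k$ and $e-d\leq n\leq e$. Each carries $r=O(\log k)$ staircases with
$$a=O(k^{5/2}n),\qquad b=O(k^{-3/2}n),\qquad\zeta b=O(\log k),$$
and possibly the small ones. Form $\T^-$ by scaling each $(a,b)$ by $1-\zeta$, omitting those with $\zeta\geq1/2$. Form $\T^+$ by scaling by $1+\zeta+1/a+1/b$. Move the entries of $\T^-$ slightly down, and those of $\T^+$ slightly up, to rational values. The inclusions required in Theorem \ref{exact} hold, and both areas are within $O(k^3n)$ of $h^0(\OO_S(n))$.

It remains to check that these lists are $s$-full for $s=20Dk^2$. In Proposition \ref{thin}, $h$ is about $n/(\sqrt{20}\,k)$ and $q=O(\log k)$. Hypothesis (1) holds for the large pairs, since $b=O(k^{-3/2}n)$. The small pairs come from a round collection and have been scaled by factors bounded above and below. So after transposing where necessary, they satisfy (2) with an absolute constant. Their total weight is $O(n^2/k^4)$, which gives (3). Theorem \ref{exact} now shows that each collection is perfect.
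\end{proof}

\begin{proof}[Proof of Theorem B]
There are countably many series, so on a very general surface of degree $d\geq c_0$ all those with $e\geq c_0$ are nonspecial. A special series is nonzero. A general $m_i$-uple point contains a general curvilinear scheme of length $m_i$, and these schemes impose the expected number of conditions. Every special series therefore has $e<c_0$ and $\sum m_i<h^0(\OO_S(e))\leq\binom{c_0+2}3$.
\end{proof}

\end{document}
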